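# Global regularity for the periodic De Gregorio equation with two sign changes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth solution of the De Gregorio equation on the circle whose initial vorticity changes sign twice is global, and that its $H^1$ norm grows at most exponentially. No symmetry, smallness, nondegeneracy or mean-zero condition is assumed. Previous global results for sign-changing data required odd symmetry or closeness to an equilibrium. The proof rests on a new monotone functional of the flow map. For any finite number of sign changes, we also show that a singularity requires either a collision of sign changes or divergence of $\int\|\omega\|_{L^1}\,dt$.

## 1. Introduction

De Gregorio's model [4] of the 3D Euler vorticity equation is

$$
\omega_t+u\omega_x=u_x\omega,\qquad u_x=H\omega,\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z. \tag{1}
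$$

Here $H$ is the Hilbert transform, with multiplier $-i\operatorname{sgn}k$. We take $\int_{\mathbb T}u=0$; other normalizations give translates of the same solution.

It is conjectured that all smooth solutions of (1) are global. See Okamoto–Sakajo–Wunsch [10], Elgindi–Jeong [5] and Jia–Stewart–Šverák [8].

### Previous results

Global regularity was known in three situations.

* **One sign.** Lei, Liu and Ren [9] treated $\omega_0\ge0$ and $\omega_0\le0$. They discovered that $\int\omega_x^2/|\omega|$ is then conserved.
* **Near equilibria.** Small perturbations of $A\sin(x-x_0)$ are global [8, 9]. So is a restricted class of perturbations of $\sin2x$ (Guo–Jiu [6]).
* **Odd data with one sign on a half-period.** Chen [1] proved global regularity in this class under an integrability condition at the zeros. When the slope at the expanding zero vanishes, he obtained a triple-exponential bound on $\|\omega\|_{L^\infty}$. Hou, Qin and Song [7] recently treated the same symmetry class for a family of equations, with a different condition at interior zeros.

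Data with very few sign changes already blow up in nearby problems. On the line, smooth data with one sign change can blow up (Chen–Hou–Huang [2]). On the circle, $C^\alpha$ data with two sign changes per period can blow up for every $\alpha<1$ [1]. If $u\omega_x$ is replaced by $a\,u\omega_x$ with any $0<a<1$, the datum $-\sin x$ blows up [7].

### New results

We regard functions on $\mathbb T$ as periodic functions on $\mathbb R$.

**Theorem 1.** *Let $\omega_0\in C^\infty(\mathbb T)$. Suppose there are $b_0<c_0<b_0+2\pi$ with*

$$
\omega_0\le0\ \text{ on }[b_0,c_0],\qquad \omega_0\ge0\ \text{ on }[c_0,b_0+2\pi]. \tag{2}
$$

*(a) The solution of (1) is smooth for all $t\ge0$, and $\|\omega(t)\|_{H^1}\le Ce^{Ct}$ with $C=C(\omega_0)$.*

*(b) If also $\omega_0'(b_0)=\omega_0'(c_0)=0$, then $\sup_{t\ge0}\|\omega(t)\|_{H^1}<\infty$. As $t\to\infty$, the negative part of $\omega$ tends uniformly to zero if $\int\omega_0\ge0$, and the positive part does so if $\int\omega_0\le0$.*

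Together with [9], this proves the conjecture for all data with at most two sign changes. Any number of further zeros without sign change is allowed. The class contains the $C^1$-open set of smooth functions with exactly two zeros, both simple.

Since $\omega(nx,t)$ is a solution whenever $\omega$ is, the theorem also covers $2\pi/n$-periodic data with two sign changes per period. In particular it covers all smooth data in the odd classes of [1, 7], without their side conditions.

**Theorem 2.** *Let $\omega_0\in C^\infty(\mathbb T)$. Suppose the circle is divided into $2n$ closed arcs on which, alternately, $\omega_0\ge0$ and $\omega_0\le0$. Let $\ell(t)$ be the smallest length of these arcs after transport by the flow of $u$. If the maximal existence time $T_*$ is finite, then*

$$
\inf_{t<T_*}\ell(t)=0\qquad\text{or}\qquad\int_0^{T_*}\|\omega(t)\|_{L^1}\,dt=\infty .
$$

We do not settle the conjecture for general data with four or more sign changes.

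### Method

Our method has a parallel in Tong's treatment [11] of the tangential Peskin problem, which is the first equation of (1) with the velocity $u=-H\omega$. Tong regards the Lagrangian stretch of a string as a function of the Eulerian position. Nonlinear expressions in the flow map then become simple expressions in the Hilbert transform, whose signs can be found. His Lemma 5.3 also shows that the identity behind [9],

$$
\frac d{dt}\int\frac{\omega_x^2}{\omega}=2\int\omega_xu_{xx}\qquad(\omega>0),
$$

does not depend on the law for $u$.

We pass between the Lagrangian and Eulerian descriptions on each interval where $\omega$ has one sign. Our functionals are defined in Lagrangian variables, where the divergences at simple zeros cancel. Their time derivatives are Eulerian quadratic forms.

The quantity $\int\omega_x^2/|\omega|$ is produced at a point $c$ where $\omega$ passes from negative to positive. We show that, to leading order, this production is at most $3/4$ of the growth of $\int|\omega|/(x-c)^2$. Hardy's inequality bounds the second integral by the first with constant $1$, so the estimate closes.

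Singular moments at the other, expanding, zero were used for odd data in [1, 2]. The use of the Mellin transform for weighted Hilbert-transform inequalities follows Córdoba–Córdoba–Fontelos [3].

We use the standard local theory ([10]; [7, Proposition 3.1]). Smooth data have a unique maximal smooth solution, its mean is conserved, and it continues as long as its $H^1$ norm stays bounded.

## 2. Lagrangian functionals

In Sections 2, 5 and 6, constants may depend on $\omega_0$ but not on $t$.

Let $\Phi(a,t)$, $a\in\mathbb R$, be the flow of $u$. Put

$$
w=|\omega_0|,\qquad h=\log\Phi_a,\qquad N(t)=\int_0^t\|u_x\|_{L^\infty}\,d\tau .
$$

Then $h_t=u_x\circ\Phi$, so $|h|\le N$. Equation (1) gives

$$
\omega\circ\Phi=\omega_0\Phi_a,\qquad \omega_x\circ\Phi=\omega_0'+\omega_0h_a. \tag{3}
$$

In particular, zeros and signs of $\omega$ are transported.

A *sign interval* is a compact interval $I$ such that $\omega_0$ vanishes at its endpoints and is either nonnegative or nonpositive on $I$. The function $w$ is smooth on $I$. Write $I_t=\Phi(I,t)$. For an endpoint $z_0$ of $I$, write $z=\Phi(z_0,t)$. Define

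$$
G_I=\int_Iwh_a^2\,da,\qquad E_I=\int_I\big(wh_a^2+2w'h_a\big)\,da,
$$

$$
Q_{I,z}=\int_Iw\left[\frac{\Phi_a^2}{(\Phi-z)^2}-\frac1{(a-z_0)^2}\right]da .
$$

By (3), $E_I$ and $Q_{I,z}$ are the increments since time $0$ of

$$
\int_{I_t}\frac{\omega_x^2}{|\omega|}\,dx\qquad\text{and}\qquad\int_{I_t}\frac{|\omega|}{(x-z)^2}\,dx,
$$

whenever these integrals are finite. The functionals $E_I$ and $Q_{I,z}$ themselves are always finite.

For a function $v$, set

$$
T_zv(x)=\partial_x\frac{v(x)-v(z)}{x-z}=\int_0^1s\,v''\big(z+s(x-z)\big)\,ds. \tag{4}
$$

**Lemma 3.** *We have*

$$
\dot E_I=2\int_{I_t}|\omega|_x\,u_{xx}\,dx,\qquad \dot Q_{I,z}=2\int_{I_t}\frac{|\omega|}{x-z}\,T_zu\,dx, \tag{5}
$$

$$
|E_I-G_I|\le CN,\qquad -CN\le Q_{I,z}\le G_I+CN. \tag{6}
$$

*If finitely many sign intervals tile a period, then*

$$
\|\omega\|_{H^1}\le C\Big(1+\sum_IG_I\Big). \tag{7}
$$

*Proof.* The function $q=\log\frac{\Phi-z}{a-z_0}$ is smooth and satisfies $|q|\le N$. Moreover

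$$
\frac{\Phi_a}{\Phi-z}=\frac1{a-z_0}+q_a,\qquad Q_{I,z}=\int_I\Big(wq_a^2+\frac{2w}{a-z_0}\,q_a\Big)da, \tag{8}
$$

and $w/(a-z_0)$ is smooth on $I$. We have $h_{at}=\Phi_a\,u_{xx}\circ\Phi$ and $q_{at}=\Phi_a\,(T_zu)\circ\Phi$. Together with (3), these give (5).

For any fixed smooth $k$ on $I$, integration by parts shows that $\int_Ikh_a$ and $\int_Ikq_a$ are $O(N)$. Hence

$$
E_I=G_I+O(N),\qquad Q_{I,z}=\int_Iwq_a^2+O(N).
$$

Differentiating the first identity in (8) in $a$ gives

$$
q_a(h_a-q_a)=q_{aa}+\frac{2q_a-h_a}{a-z_0}.
$$

Since $w$ vanishes at both endpoints, $\int_Iwq_{aa}=-\int_Iw'q_a$. Therefore $\int_Iwq_a(h_a-q_a)=O(N)$. Now $h_a^2\ge q_a^2+2q_a(h_a-q_a)$ gives $\int_Iwq_a^2\le G_I+CN$, which proves (6).

Finally, (3) gives

$$
\|\omega_x\|_{L^2}^2=\int_{\mathbb T}(\omega_0'+\omega_0h_a)^2\Phi_a\,da\le4\pi\|\omega_0'\|_{L^\infty}^2+2\|\omega\|_{L^\infty}\sum_IG_I .
$$

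Since $\omega$ has a zero, $\|\omega\|_{L^\infty}\le\sqrt{2\pi}\,\|\omega_x\|_{L^2}$. This proves (7). ∎

## 3. Quadratic forms on the half-line

Let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2(0,\infty)$. On this space define

$$
\mathsf Hk(x)=\frac1\pi\,\mathrm{p.v.}\!\int_0^\infty\frac{k(y)}{x-y}dy,\qquad
\mathsf Sk(x)=\frac1\pi\int_0^\infty\frac{k(y)}{x+y}dy,\qquad
\mathsf Mk(x)=\int_0^1s\,k(sx)\,ds .
$$

The Mellin transform $\hat k(\xi)=\int_0^\infty k(x)x^{-1/2-i\xi}dx$ is an isometry onto $L^2(\mathbb R,d\xi/2\pi)$. Put $p=\frac12+i\xi$, and recall that

$$
\mathrm{p.v.}\!\int_0^\infty\frac{y^{p-1}}{1-y}dy=\pi\cot\pi p,\qquad\int_0^\infty\frac{y^{p-1}}{1+y}dy=\frac\pi{\sin\pi p}.
$$

Thus $\mathsf H$, $\mathsf S$ and $\mathsf M$ have the respective multipliers

$$
-i\tanh\pi\xi,\qquad\frac1{\cosh\pi\xi},\qquad\frac1{p+1}.
$$

Let $\mathcal X$ be the space of real Lipschitz functions on $[0,\infty)$ with $f(0)=0$ and $f'\in L^2$. For such $f$ we have $f/x\in L^2$. Write $f^\sharp=\widehat{f/x}$, so that $\widehat{f'}=pf^\sharp$. For $f,g\in\mathcal X$ define

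$$
\begin{aligned}
D(f)&=2\langle f/x,\mathsf M\mathsf Hf'\rangle,&\qquad D_*(f)&=2\langle f/x,\mathsf Hf'\rangle,\\
X(f,g)&=2\langle f/x,\mathsf M\mathsf Sg'\rangle,& Y(f,g)&=2\langle f',\mathsf Sg'\rangle .
\end{aligned}
$$

Using

$$
\frac p{p+1}=\frac{\frac34+\xi^2+i\xi}{\frac94+\xi^2},
$$

we obtain

$$
D(f)=\int\frac{2\xi\tanh\pi\xi}{\frac94+\xi^2}\,|f^\sharp|^2\,\frac{d\xi}{2\pi},\qquad
D_*(f)=\int2\xi\tanh(\pi\xi)\,|f^\sharp|^2\,\frac{d\xi}{2\pi}. \tag{9}
$$

In particular $0\le D\le D_*$. If $P$ and $(xP)'$ both belong to $\mathcal X$, then $((xP)')^\sharp=(p+1)P^\sharp$, so

$$
D\big((xP)'\big)=D_*(P). \tag{10}
$$

The next inequality replaces odd symmetry. The functions $f$ and $g$ will be the vorticity on the two sides of a zero, and they need not be related.

**Lemma 4.** *For all $f,g\in\mathcal X$,*

$$
\tfrac83Y(f,g)-X(f,g)-X(g,f)\le\tfrac34\big(D(f)+D(g)\big).
$$

*Proof.* The left side equals $\int m(\xi)\operatorname{Re}\big(f^\sharp\overline{g^\sharp}\big)\frac{d\xi}{2\pi}$, where

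$$
m(\xi)=\frac4{\cosh\pi\xi}\left[\frac43\Big(\frac14+\xi^2\Big)-\frac{\frac34+\xi^2}{\frac94+\xi^2}\right]
=\frac{4\big(\frac73\xi^2+\frac43\xi^4\big)}{(\frac94+\xi^2)\cosh\pi\xi}.
$$

Since $\frac{3\pi}4>\frac73$ and $\frac{\pi^3}8>\frac43$, we have

$$
\tfrac73\xi^2+\tfrac43\xi^4\le\tfrac34\big(\pi\xi^2+\tfrac{\pi^3}6\xi^4\big)\le\tfrac34\,\xi\sinh\pi\xi .
$$

Now use $2\operatorname{Re}(f^\sharp\overline{g^\sharp})\le|f^\sharp|^2+|g^\sharp|^2$ and (9). ∎

The multiplier of $D$ vanishes at $\xi=0$, so $8/3$ is the only coefficient for which such an inequality can hold.

**Lemma 5.** *There is an absolute constant $C$ such that the following hold.*

*(i) If $g\in\mathcal X$ is supported in $[0,1]$, then $\big(\int_0^1g\,x^{-5/4}dx\big)^2\le CD(g)$.*

*(ii) Let $P\in\mathcal X$. Put $P_1(x)=P(x-1)$ for $x\ge1$ and $P_1=0$ on $[0,1]$. Then*

$$
\Big(\int_0^\infty\frac{P(x)}{x(1+x)}\,dx\Big)^2\le C\big(D(P)+D(P_1)\big).
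$$

*Proof.* Call $\psi\in C^1(0,\infty)$ *admissible* if

$$
|\psi|+x|\psi'|\le C_\psi\min(x^{-5/4},x^{-2}),\qquad\int_0^\infty\psi\sqrt x\,dx=0 .
$$

Then $\widehat{x\psi}$ is the Fourier transform of $\tau\mapsto e^{3\tau/2}\psi(e^\tau)$. This function has integral zero, and both it and its derivative decay exponentially. Hence $\int(\xi^{-2}+\xi^2)|\widehat{x\psi}|^2d\xi<\infty$.

The reciprocal of the multiplier of $D$ is at most $C(\xi^{-2}+\xi^2)$. So Cauchy–Schwarz gives, for $f\in\mathcal X$,

$$
\Big|\int_0^\infty f\psi\,dx\Big|=|\langle f/x,x\psi\rangle|\le C'_\psi\,D(f)^{1/2}. \tag{11}
$$

For (i), extend $x^{-5/4}$ from $(0,1]$ to an admissible function.

For (ii), fix $\zeta\in C_c^\infty(0,\infty)$ such that $\psi_0=\frac1{x(1+x)}-\zeta$ is admissible. Then fix $\zeta_1\in C_c^\infty(0,1)$ such that $\psi_1=\zeta(\cdot-1)-\zeta_1$ is admissible. The integral in (ii) equals $\int P\psi_0+\int P_1\psi_1$, and (11) applies to each term. ∎

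## 4. The main inequality

This section concerns a fixed function on the line, and all constants are absolute. Write

$$
\Lambda\omega(x)=\frac1\pi\,\mathrm{p.v.}\!\int_{\mathbb R}\frac{\omega(x)-\omega(y)}{(x-y)^2}\,dy .
$$

This equals $H\omega'$ both for periodic and for compactly supported $\omega$.

Let $\omega\in C^\infty(\mathbb R)$ be bounded together with its first two derivatives. Let $b<c$ be zeros of $\omega$, and assume

$$
\omega\le0\ \text{ on }[b,c],\qquad\int_c^x\omega\ge0\ \ (x\ge c),\qquad\int_x^b\omega\ge0\ \ (x\le b). \tag{12}
$$

Put $\varphi(x)=\frac1{x-c}-\frac1{x-b}$. Define four linear functionals of $v$, which by (4) depend only on $v''$:

$$
\begin{aligned}
\mathcal E[v]&=2\int_b^c|\omega|'\,v''\,dx,&\qquad
\mathcal A[v]&=2\int_c^\infty\omega\,\varphi\,(T_cv-T_bv)\,dx,\\
\mathcal B[v]&=2\int_b^c\frac{|\omega|}{x-c}\,T_cv\,dx,&
\mathcal R[v]&=2\int_b^c\frac{|\omega|}{x-b}\,T_bv\,dx .
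\end{aligned}
$$

**Proposition 6.** *There are absolute constants $K,\kappa>0$ such that, if (12) holds and $u''=\Lambda\omega$, then*

$$
\tfrac83\mathcal E[u]-\mathcal A[u]-\mathcal B[u]+K\mathcal R[u]\le0, \tag{13}
$$

$$
\mathcal R[u]\le-\frac\kappa{(c-b)^3}\Big(\int_b^c|\omega|\Big)^2. \tag{14}
$$

*Proof.*

**Step 0: reductions.** Under translation and dilation all four functionals change by the same factor, and (14) scales consistently. So we take $b=-1$ and $c=0$. Then $\varphi=\frac1{x(1+x)}$.

We may assume that $\omega$ has compact support. To see this, let $\chi\in C_c^\infty$ be even, equal to $1$ on $[-1,1]$, and nonincreasing on $[0,\infty)$. Integration by parts shows that $\omega_n=\chi(\cdot/n)\,\omega$ satisfies (12). Also $\Lambda\omega_n\to\Lambda\omega$ pointwise and boundedly. Since $\omega\varphi\in L^1(0,\infty)$, all four functionals converge by dominated convergence.

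Split $\omega$ into its restrictions to $(-\infty,-1)$, $(-1,0)$ and $(0,\infty)$. Let $u^l,u^m,u^r$ be their convolutions with $\frac1\pi\log|x|$. Up to an affine function, $u=u^l+u^m+u^r$.

Each restriction is Lipschitz and piecewise smooth. So the second derivatives of these potentials are smooth except for at most logarithmic singularities at $-1$ and $0$, where $\omega$ vanishes. Consequently all integrals below converge, and the integrations by parts have no boundary terms.

For $x,y>0$ define

$$
f(x)=\omega(x),\qquad g(y)=-\omega(-y)\,\mathbf 1_{y<1},\qquad\check g(y)=-\omega(y-1)\,\mathbf 1_{y<1},
$$

$$
F(x)=\int_0^xf,\qquad P=F\varphi,\qquad\tilde f=(xP)'=\Big(\frac F{1+x}\Big)'.
$$

By (12), $g$, $\check g$, $F$ and $P$ are nonnegative. The function $F$ is $O(x^2)$ at $0$ and constant for large $x$. Thus $f,g,\check g,P,\tilde f\in\mathcal X$. Since $-\varphi'/\varphi=\frac1x+\frac1{1+x}$,

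$$
f\varphi=P'+\frac Px+\frac P{1+x}=\frac{\tilde f}x+\frac P{1+x}. \tag{15}
$$

All error terms will be bounded by the product of

$$
\alpha=\int_0^\infty F\varphi^2\,dx=\int_0^\infty P\varphi\,dx\qquad\text{and}\qquad\beta=\int_0^1\frac{g(y)}{y(1-y)}\,dy .
$$

**Step 1: the left field.** Let $F_-(z)=\int_z^{-1}\omega\ge0$ for $z\le-1$. For $x>-1$,

$$
(u^l)'(x)=\frac1\pi\int_{-\infty}^{-1}\frac{F_-(z)}{(x-z)^2}\,dz .
$$

So $(u^l)''\le0$ and $(u^l)'''\ge0$ there. By (4), and one integration by parts in $\mathcal E$,

$$
\mathcal E[u^l]\le0,\qquad\mathcal B[u^l]\ge0,\qquad\mathcal R[u^l]\le0. \tag{16}
$$

For $x>0$, the function

$$
\Psi(x):=(T_0-T_{-1})u^l(x)=\frac1\pi\int_{-\infty}^{-1}\frac{F_-(z)}{(x-z)^2\,z(z+1)}\,dz
$$

is nonnegative and nonincreasing. Hence

$$
\mathcal A[u^l]=-2\int_0^\infty F\,(\varphi\Psi)'\,dx\ge0. \tag{17}
$$

**Step 2: the right field.** For $y>0$,

$$
-(u^r)''(-y)=\mathsf Sf'(y)=\frac2\pi\int_0^\infty\frac{F(x)}{(x+y)^3}\,dx\ge0. \tag{18}
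$$

It follows that

$$
\mathcal E[u^r]=Y(f,g),\qquad\mathcal B[u^r]=X(g,f),\qquad\mathcal R[u^r]\le0. \tag{19}
$$

The primitive of $f-\tilde f$ is $xF/(1+x)\ge0$. Applying the integral formula in (18) to $f-\tilde f$ gives

$$
X(g,f)\ge X(g,\tilde f), \tag{20}
$$

$$
Y(f,g)-Y(\tilde f,g)=\frac{12}\pi\int_0^\infty\!\!\int_0^1\frac{xF(x)\,g(y)}{(1+x)(x+y)^4}\,dy\,dx\le\frac{24}\pi\,\alpha\beta. \tag{21}
$$

The last step uses $x^3(1+x)y\le2(x+y)^4$ for $0<y<1$.

Next, for $x>0$ and $z\le0$, integration by parts gives

$$
\frac{u^r(x)-u^r(z)}{x-z}=\frac1\pi\,\mathrm{p.v.}\!\int_0^\infty\frac{F(y)}{(x-y)(y-z)}\,dy .
$$

Subtract the case $z=-1$ from the case $z=0$. The right side becomes $\mathsf HP$. Differentiating, and using $P(0)=0$, we get $(T_0-T_{-1})u^r=\mathsf HP'$.

Now use (15) and $\langle P',\mathsf HP'\rangle=0$. With $P_1$ as in Lemma 5,

$$
\mathcal A[u^r]=2\Big\langle\frac Px+\frac P{1+x},\,\mathsf HP'\Big\rangle=D_*(P)+D_*(P_1). \tag{22}
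$$

This exact positivity is the reason for the choice of $\varphi$.

**Step 3: the middle field.** For $0<y<1$ we have

$$
(u^m)''(-y)=-\mathsf Hg'(y),\qquad(u^m)''(y-1)=-\mathsf H\check g'(y).
$$

Therefore

$$
\mathcal E[u^m]=0,\qquad\mathcal B[u^m]=D(g),\qquad\mathcal R[u^m]=-D(\check g). \tag{23}
$$

For $x>0$,

$$
(u^m)''(x)=\mathsf Sg'(x)=\frac1\pi\int_0^1\frac{g(y)}{(x+y)^2}\,dy\ge0 .
$$

So $T_0u^m=\mathsf M\mathsf Sg'\ge0$ there. By (15) and $P\ge0$,

$$
2\int_0^\infty f\varphi\,T_0u^m\,dx\ge X(\tilde f,g).
$$

For the other part of $\mathcal A[u^m]$, write $T_{-1}u^m(x)=\frac1\pi\int_0^1k(x,y)g(y)\,dy$, where

$$
k(x,y)=\frac1{(1+x)^2}\log\frac{x+y}{1-y}-\frac1{(1+x)(x+y)} .
$$

Since $y\le x+y\le1+x$, the absolute value of the logarithm is at most $\frac{1+x}{y(1-y)}$. Using also $(x+y)^2\ge xy$, we find

$$
|k|\le\frac2{(1+x)\,y(1-y)},\qquad|\partial_xk|\le\frac5{x(1+x)\,y(1-y)} .
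$$

As $|\varphi'|\le2\varphi/x$, this gives $|\partial_x(\varphi k)|\le9\varphi^2/(y(1-y))$. Hence

$$
\Big|2\int_0^\infty f\varphi\,T_{-1}u^m\,dx\Big|=\Big|2\int_0^\infty F\,(\varphi\,T_{-1}u^m)'\,dx\Big|\le\frac{18}\pi\,\alpha\beta .
$$

We conclude that

$$
\mathcal A[u^m]\ge X(\tilde f,g)-\tfrac{18}\pi\,\alpha\beta. \tag{24}
$$

**Step 4: summation.** Let $\Sigma=\frac83\mathcal E[u]-\mathcal A[u]-\mathcal B[u]$. Combining (16), (17) and (19)–(24) gives

$$
\Sigma\le\Big[\tfrac83Y(\tilde f,g)-X(\tilde f,g)-X(g,\tilde f)\Big]-D(g)-D_*(P)-D_*(P_1)+C\alpha\beta .
$$

By Lemma 4 and (10), the bracket is at most $\frac34\big(D_*(P)+D(g)\big)$. By Lemma 5(ii), $\alpha^2\le C\big(D_*(P)+D_*(P_1)\big)$. Young's inequality therefore gives

$$
\Sigma\le-\tfrac14D(g)+C\beta^2 .
$$

We have $\beta=\int g/y+\int\check g/y$. Since $g,\check g\ge0$, Lemma 5(i) and Hölder's inequality give

$$
\int g=\int\check g\le\int\frac{\check g}y\le CD(\check g)^{1/2}, \tag{25}
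$$

$$
\int\frac gy\le\Big(\int g\,y^{-5/4}\Big)^{4/5}\Big(\int g\Big)^{1/5}\le CD(g)^{2/5}D(\check g)^{1/10}.
$$

Another use of Young's inequality yields $\Sigma\le KD(\check g)$ for an absolute constant $K$.

Finally, (16), (19) and (23) give $\mathcal R[u]\le-D(\check g)$. This proves (13). Together with (25), it proves (14). ∎

## 5. Proof of Theorem 1

The symmetry $\omega(x,t)\mapsto-\omega(-x,t)$ preserves (1) and the class (2), and it reverses the sign of the mean. So we may assume

$$
M:=\int_{\mathbb T}\omega_0\ge0 .
$$

Put $I_-=[b_0,c_0]$, $I_+=[c_0,b_0+2\pi]$, $b=\Phi(b_0,t)$ and $c=\Phi(c_0,t)$.

**The hypothesis (12) holds at every time.** By (3), $\omega\le0$ on $[b,c]$ and $\omega\ge0$ on $[c,b+2\pi]$. On $[c,c+2\pi]$, the function $\int_c^x\omega$ first increases from $0$ and then decreases to $M\ge0$, so it is nonnegative. Each further period adds $M$. The same argument, read from right to left, applies to $\int_x^b\omega$.

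**The monotone functional.** By (5),

$$
\dot E_{I_+}-\dot E_{I_-}=2\int_{\mathbb T}\omega_xH\omega_x=0 .
$$

Both functionals vanish at $t=0$, so $E_{I_+}=E_{I_-}=:E$. With $\varphi(x,t)=\frac1{x-c}-\frac1{x-b}$, define

$$
B=Q_{I_-,c},\qquad R=Q_{I_-,b},\qquad
A=\int_{c_0}^\infty\omega_0(a)\Big[\Phi_a^2\,\varphi(\Phi,t)^2-\varphi(a,0)^2\Big]da .
$$

By (8), the integrand of $A$ is smooth up to $a=c_0$. It and its time derivative are $O(a^{-2})$ at infinity, locally uniformly in $t$. As in Lemma 3,

$$
\partial_t\big[\Phi_a\,\varphi(\Phi,t)\big]=\Phi_a\,(T_cu-T_bu)\circ\Phi .
$$

Thus $\dot E,\dot A,\dot B,\dot R$ are exactly $\mathcal E[u],\mathcal A[u],\mathcal B[u],\mathcal R[u]$. Proposition 6 gives the monotonicity formula

$$
\frac d{dt}\Big(\frac83E-A-B+KR\Big)\le0 .
$$

All four terms vanish at $t=0$, so

$$
\tfrac83E\le A+B-KR. \tag{26}
$$

**An upper bound for $A$.** For $x>c$ we have $0\le\varphi\le1/(x-c)$. So the part of $A$ over $I_+$ is at most

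$$
Q_{I_+,c}+\int_{I_+}\omega_0\big[(a-c_0)^{-2}-\varphi(a,0)^2\big]da=Q_{I_+,c}+C .
$$

The remaining part equals $\int_{b+2\pi}^\infty\omega\varphi^2dx$ minus a constant.

For $n\ge1$, on $[b+2\pi n,\,b+2\pi(n+1)]$ the function $\omega$ is nonpositive before $c+2\pi n$ and nonnegative after it. Since $\varphi^2$ is decreasing, the integral of $\omega\varphi^2$ over this interval is at most

$$
M\,\varphi(c+2\pi n,t)^2\le\frac M{(2\pi n)^2}.
$$

Summing over $n$ gives

$$
A\le Q_{I_+,c}+C. \tag{27}
$$

**Proof of (a).** By (26), (27) and (6),

$$
\tfrac83E\le G_{I_+}+G_{I_-}+C(1+N)\le2E+C(1+N).
$$

Since $\frac83>2$, we get $E\le C(1+N)$. Then (6) and (7) give $\|\omega\|_{H^1}\le C(1+N)$. Consequently

$$
\dot N=\|H\omega\|_{L^\infty}\le C\|\omega\|_{H^1}\le C(1+N).
$$

By Grönwall's inequality, $\|\omega(t)\|_{H^1}\le Ce^{Ct}$ throughout the interval of existence. The solution is therefore global.

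**Proof of (b).** Now $w=|\omega_0|$ is a nonnegative $C^{1,1}$ function on $\mathbb R$, so $(w')^2\le2\|w''\|_{L^\infty}w$. Hence

$$
J_\pm(t)=\int_{(I_\pm)_t\cap\{\omega\ne0\}}\frac{\omega_x^2}{|\omega|}\,dx
$$

is finite and equals $E(t)+J_\pm(0)$.

By (3), $\omega$ vanishes to second order at $c$. So $Z_\pm=\int_{(I_\pm)_t}|\omega|(x-c)^{-2}dx$ is finite. Integration by parts and Cauchy–Schwarz give

$$
Z_\pm=\int_{(I_\pm)_t}\frac{|\omega|_x}{x-c}\,dx\le(J_\pm Z_\pm)^{1/2}.
$$

Therefore $Q_{I_\pm,c}\le Z_\pm\le J_\pm\le E+C$. Also

$$
R\ge-\int_{I_-}\frac w{(a-b_0)^2}\,da\ge-C .
$$

Now (26) and (27) give $\frac83E\le2E+C$, so $J_\pm\le C$. Since

$$
\|\omega_x\|_{L^2}^2\le\|\omega\|_{L^\infty}(J_++J_-)\le C\|\omega_x\|_{L^2},
$$

the $H^1$ norm is bounded.

Let $\nu(t)=\int_b^c|\omega|$. From (14), $c-b<2\pi$ and $R\ge-C$, we get $\int_0^\infty\nu^2dt<\infty$. The derivative $\dot\nu=2\int_b^c|\omega|u_x$ is bounded, so $\nu\to0$. Thus the negative part of $\omega$ tends to zero in $L^1$. It is bounded in $H^1$, so it tends to zero uniformly. ∎

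## 6. Proof of Theorem 2

Suppose that $T_*<\infty$, that $\ell(t)\ge3\delta>0$ on $[0,T_*)$, and that $\int_0^{T_*}\|\omega\|_{L^1}dt<\infty$. We show that $\|\omega\|_{H^1}$ stays bounded, which is a contradiction. Constants may now depend on $\delta$.

The given arcs are sign intervals. Let $E$ and $G$ be the sums of $E_I$ and $G_I$ over them. Fix a smooth even function $0\le\chi\le1$, equal to $1$ on $[-\delta,\delta]$ and supported in $(-2\delta,2\delta)$.

Let $c=\Phi(c_0,t)$ range over the endpoints with a nonpositive arc on the left and a nonnegative arc on the right. For $x\ge0$ put

$$
f_c(x)=\chi(x)\,\omega(c+x)\ge0,\qquad g_c(x)=-\chi(x)\,\omega(c-x)\ge0 .
$$

**Growth of $E$.** Write $\omega=\omega_+-\omega_-$. By (5), the skew-symmetry of $H$, and integration by parts,

$$
\dot E=-4\int_{\mathbb T}\omega_+'\,H\omega_-'\,dx=\frac8\pi\int_{\mathbb T}\int_{\mathbb R}\frac{\omega_+(x)\,\omega_-(y)}{(x-y)^3}\,dy\,dx .
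$$

Pairs with $y>x$ contribute nonpositively. Pairs with $x-y\ge\delta$ contribute at most $C\|\omega\|_{L^1}^2$. Every other contributing pair straddles one of the points $c$ and lies within distance $\delta$ of it. Since

$$
Y(f_c,g_c)=\frac4\pi\iint\frac{f_c(x)\,g_c(y)}{(x+y)^3}\,dx\,dy,
$$

we obtain

$$
\dot E\le2\sum_cY(f_c,g_c)+C\|\omega\|_{L^1}^2. \tag{28}
$$

**Localized moments.** Let $I,I'$ be the two arcs meeting at $c_0$, and set

$$
V_c=\int_{I\cup I'}w\left[\frac{\chi(\Phi-c)^2\,\Phi_a^2}{(\Phi-c)^2}-\frac{\chi(a-c_0)^2}{(a-c_0)^2}\right]da\ \le\ Q_{I,c}+Q_{I',c}+C .
$$

Each arc has exactly one endpoint of this type. So (6) gives

$$
\sum_cV_c\le G+C(1+N). \tag{29}
$$

At a fixed time, translate $c$ to $0$. As in Lemma 3,

$$
\dot V_c=2\int\frac{\chi^2|\omega|}x\,T_0u\,dx+\int\frac{(\chi^2)'\,|\omega|}{x^2}\,\big(u(x)-u(0)\big)\,dx .
$$

Let $v=\frac1\pi\log|\cdot|*(\chi\omega)$. By the definitions of $D$ and $X$, and Lemma 4,

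$$
2\int\frac{\chi|\omega|}x\,T_0v\,dx=D(f_c)+D(g_c)+X(f_c,g_c)+X(g_c,f_c)\ge\tfrac83Y(f_c,g_c).
$$

We claim that $\dot V_c$ differs from this integral by at most $C\|\omega\|_{L^1}\|\omega\|_{H^1}$. There are two regions.

* On $|x|\le\delta/2$ we have $\chi=1$ and $|(u-v)''|=|\Lambda((1-\chi)\omega)|\le C\|\omega\|_{L^1}$. Also $\int_{|x|\le\delta/2}|\omega|/|x|\le C\|\omega\|_{H^1}$, because $\omega(0)=0$.
* On $\delta/2\le|x|\le2\delta$, each of $|T_0u|$, $|T_0v|$ and $|u(x)-u(0)|$ is at most $C(\|u'\|_{L^\infty}+\|v'\|_{L^\infty})\le C\|\omega\|_{H^1}$.

This proves the claim. With (28), it gives

$$
\frac d{dt}\Big(E-\frac34\sum_cV_c\Big)\le C\|\omega\|_{L^1}\|\omega\|_{H^1}.
$$

**Conclusion.** Integrate in time, and use (29) and $E\ge G-CN$. We get

$$
\tfrac14G\le C(1+N)+C\int_0^t\|\omega\|_{L^1}\|\omega\|_{H^1}\,d\tau .
$$

By (7) and $N\le C\int_0^t\|\omega\|_{H^1}d\tau$,

$$
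\|\omega(t)\|_{H^1}\le C+C\int_0^t\big(1+\|\omega\|_{L^1}\big)\|\omega\|_{H^1}\,d\tau .
$$

Grönwall's inequality bounds $\|\omega\|_{H^1}$ on $[0,T_*)$. ∎
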